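\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}
\setlist{noitemsep,topsep=2pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\EVAL}{\operatorname{EVAL}}
\newcommand{\Holant}{\operatorname{Holant}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\red}{\le_{\mathrm T}^{\mathrm P}}

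\title{\textbf{Degree three suffices: a dichotomy for graph homomorphisms with nonnegative weights on cubic graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nonnegative symmetric matrix $A$ defines a partition function $Z_A(\cdot)$, a weighted count of graph homomorphisms. Bulatov and Grohe determined the matrices for which $Z_A(\cdot)$ is \#P-hard. Govorov, Cai and Dyer showed that hardness persists on graphs of maximum degree $\Delta$, for some $\Delta$ depending on $A$, and left open whether one bound serves for all $A$. For $\{0,1\}$-matrices, Dyer and Greenhill conjectured in 2000 that $\Delta=3$ does. We prove this conjecture, and prove it for all nonnegative edge and vertex weights. More precisely, either the partition function is computable in polynomial time on all graphs, or, for every $d\ge3$ and every $g$, it is \#P-hard on simple $d$-regular bipartite graphs of girth at least $g$. The bound three is optimal. We also show that no universal degree bound exists for symmetric integer matrices with mixed signs, or for nonnegative matrices that are not symmetric.
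\end{abstract}

\section{Introduction}

A homomorphism from a graph $G$ to a graph $H$ is a map $V(G)\to V(H)$ that sends edges to edges. Proper colorings and independent sets of $G$ are the homomorphisms to two particular kinds of target. If the target carries edge weights, given by a symmetric $m\times m$ matrix $A$, and vertex weights, given by a matrix $D=\diag(D_1,\dots,D_m)$, the weighted number of homomorphisms is
\begin{equation}\label{eq:Z}
Z_{A,D}(G)=\sum_{\xi\colon V(G)\to[m]}\ \prod_{v\in V(G)}D_{\xi(v)}\prod_{(u,v)\in E(G)}A_{\xi(u),\xi(v)} .
\end{equation}
We write $Z_A$ when $D$ is the identity. In statistical physics, \eqref{eq:Z} is the partition function of a spin system with $m$ states.

For each fixed $A$, computing $Z_A(\cdot)$ is either in polynomial time or \#P-hard. This was proved by Dyer and Greenhill~\cite{DG,DGc} for $\{0,1\}$-matrices, by Bulatov and Grohe~\cite{BG} for nonnegative matrices, by Goldberg, Grohe, Jerrum and Thurley~\cite{GGJT} for real matrices, and by Cai, Chen and Lu~\cite{CCL} for complex matrices. Recently Liu and Meng~\cite{LM} classified all nonnegative matrices on planar inputs; Cai and Tang~\cite{CT} independently treated the entrywise positive, positive definite case.

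Each of the four dichotomies for general graphs is now known to hold on graphs of bounded degree. The $\{0,1\}$ case is already in~\cite{DG}, the nonnegative case is due to Govorov, Cai and Dyer~\cite{GCD}, and the real and complex cases are due to Cai and Govorov~\cite{CG}. In all these results the degree bound depends on the matrix. Dyer and Greenhill conjectured that maximum degree three is enough for every hard unweighted target. Govorov, Cai and Dyer recorded as open the weaker question of whether there is any universal bound, for $\{0,1\}$-matrices or for nonnegative ones. Xia~\cite{Xia} showed that there is none for complex matrices, unless \#P collapses to polynomial time. On regular graphs, classifications are known for two-state spin systems~\cite{CK} and for Boolean ternary constraints on cubic bipartite graphs~\cite{FC,CFL,Liu}. To our knowledge, no universal bound was known for targets of arbitrary size.

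We prove the Dyer--Greenhill conjecture and extend it to all nonnegative weights. In every hard case, $Z_{A,D}(\cdot)$ remains \#P-hard on simple cubic bipartite graphs of arbitrarily large girth, and the same holds for every degree $d\ge3$. Graphs of maximum degree two are unions of paths and cycles, on which \eqref{eq:Z} is computed by matrix multiplication. So three is the exact threshold for every hard nonnegative target.

The difficulty lies in singular matrices. If $A$ is nonsingular, interpolation on long paths simulates an edge that forces its endpoints to agree, and a vertex of high degree can be split into vertices of degree three. If $A$ is singular, paths yield only the projection onto its range. The proofs in~\cite{DG,GCD} restore full rank by using many parallel paths, and this makes the degree depend on $A$. We do not try to restore the rank. We work inside the range, where a vertex of degree three becomes a linear map $S\colon V\to V\otimes V$ and a path becomes a positive definite operator $K$. The Perron vector $e$ of $K$ allows us to normalize $S$ so that closing either output with $e$ leaves the identity. This is the only algebraic information about $A$ that we keep.

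We then pass to a smallest subspace, containing $e$ and of dimension at least two, to which interpolation can confine the wires of a network. Minimality has a strong consequence, similar to Schur's lemma. The operators that can be simulated, commute with $K$ and fix $e$ form a single one-parameter family $K_z$, and parallel composition adds the parameters. It follows that the value of a certain network is a perfect $k$th power as a function of each edge parameter, and hence a perfect $k$th power outright. Its $k$th root turns out to be a permanent in which permutations are weighted by their number of cycles, and the ordinary permanent can be read off from it. The exponent $k$ reflects a real phenomenon, since $Z_{A\otimes A}=Z_A^2$. The only hardness result we use is Valiant's theorem on the permanent, so we also obtain a new proof of the Bulatov--Grohe dichotomy.

Several of our tools come from earlier work. Interpolation goes back to Valiant~\cite{Val2}, its spectral form is used throughout~\cite{DG}, and extrapolation to a path of length zero is central to~\cite{GCD}. Splitting a rank-one edge into two unary weights, in order to stay within regular bipartite graphs, is an idea of Fan and Cai~\cite{FC}. Extremal choices among simulable matrices also appear in~\cite{LM,CT}, where they are combined with thickening and lead to different structure.

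\section{Preliminaries}\label{sec:prelim}

All weights are algebraic, and $\R$ and $\C$ denote the real and the complex algebraic numbers. Every reduction computes in a fixed number field, in the standard model~\cite{Len}. We write $\red$ for polynomial-time Turing reducibility, $[n]$ for $\{1,\dots,n\}$, and $\cyc(\sigma)$ for the number of cycles of a permutation $\sigma$, fixed points included.

For $d,g\ge3$, let $\cG_{d,g}$ be the class of connected simple $d$-regular bipartite graphs of girth at least $g$. It is nonempty: take a $d$-regular graph of girth at least $g$, which exists by~\cite{ES}, and a component of its bipartite double cover.

\begin{definition}
$\EVAL(A,D)$ is the problem of computing $Z_{A,D}(G)$ for a graph $G$, which may have multiple edges. $\EVAL_{d,g}(A,D)$ is its restriction to $G\in\cG_{d,g}$.
\end{definition}

The \emph{support graph} of a nonnegative matrix $A$ is the bipartite graph on its rows and columns in which row $i$ is adjacent to column $j$ when $A_{ij}>0$. Each component with at least one edge, say with row set $I$ and column set $J$, determines a \emph{block}, the $I\times J$ submatrix of $A$. We call $A$ \emph{block-rank-$1$} if all its blocks have rank one. A block of rank one has no zero entries, so this agrees with the definition in~\cite{GCD}.

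\begin{theorem}[Bulatov and Grohe~\cite{BG}; Govorov, Cai and Dyer~\cite{GCD}]\label{thm:old}
Let $A$ be nonnegative and symmetric, and let $D$ be positive diagonal. If $A$ is block-rank-$1$, then $\EVAL(A,D)$ is in polynomial time. Otherwise there is a $\Delta$, depending on $A$ and $D$, such that $\EVAL(A,D)$ is \#P-hard on simple graphs of maximum degree at most $\Delta$.
\end{theorem}

We do not use Theorem~\ref{thm:old}. We use the following two classical results.

\begin{theorem}[Valiant~\cite{Val1}]\label{thm:val}
Computing the permanent of a $\{0,1\}$-matrix is \#P-hard.
\end{theorem}

\begin{theorem}[Perron--Frobenius; see~\cite{HJ}]\label{thm:PF}
Let $M$ be a nonnegative irreducible matrix with positive diagonal. Then $M$ has an algebraically simple eigenvalue $\lambda>0$ with positive left and right eigenvectors, and all other eigenvalues have modulus less than $\lambda$. The matrices $\lambda^{-t}M^t$ converge to a positive matrix of rank one.
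\end{theorem}

\paragraph{Networks.}
Let $V$ be a finite-dimensional space over $\C$ with a Hermitian inner product. A \emph{signature} is a linear map $F\colon V^{\otimes a}\to V^{\otimes b}$, where $a,b\ge0$, and $F^*$ is its adjoint. A vector is a signature with $a=0$ and $b=1$. A \emph{network} over a set $\cF$ of signatures is a directed multigraph, with loops allowed, whose nodes are labeled from $\cF$. A node labeled $F$ has $a$ ordered incoming and $b$ ordered outgoing edges, called \emph{wires}. To evaluate a network, assign a basis vector of $V$ to each wire, multiply the corresponding matrix entries of the nodes, and sum over all assignments. The value does not depend on the basis. For finite $\cF$, computing it is the problem $\Holant(\cF)$.

A \emph{gadget} is a network with dangling wires, and it defines a signature in the same way. Compositions and tensor products are given by gadgets. So is the partial trace $\tr_2 X$ of an operator $X$ on $V\otimes V$, which joins the second output to the second input.

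\begin{definition}\label{def:closure}
The \emph{closure} $\langle\cF\rangle$ is the smallest set of signatures that contains $\cF$ and the identity $\id$ of $V$ and is closed under the following operations.
\begin{enumerate}[label=(\roman*)]
\item Form a gadget, or multiply by a scalar.
\item Take $F\colon V^{\otimes a}\to V^{\otimes b}$ and positive semidefinite operators $X$ on $V^{\otimes b}$ and $Y$ on $V^{\otimes a}$, all three in the set. Using the spectral decompositions of $X$ and $Y$, write
\[
X^tFY^t=\sum_{\mu\in\Sigma}\mu^tF_\mu\qquad(t\ge1),
\]
where $\Sigma$ is a finite set of positive numbers and each $F_\mu\ne0$. If $\Sigma\neq\emptyset$, form either $F_{\max\Sigma}$, or $\sum_\mu\chi(\mu)F_\mu$ for a homomorphism $\chi\colon\Lambda\to\C^\times$, where $\Lambda$ is a multiplicative group of positive numbers containing $\Sigma$.
\end{enumerate}
\end{definition}

By Lemma~\ref{lem:interp}, $\Holant(\cF')\red\Holant(\cF)$ for every finite $\cF'\subseteq\langle\cF\rangle$. If $\cF$ is closed under adjoints, then so is $\langle\cF\rangle$, by induction: reverse the gadget in (i), and exchange $X$ with $Y$ and conjugate $\chi$ in (ii).

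Let $X\in\langle\cF\rangle$ be positive semidefinite and nonzero. By (ii), the closure contains the orthogonal projections onto the range of $X$ and onto its top eigenspace. If $X$ is positive definite, the closure also contains $X^{-1}$ and every $\chi(X)$, the operator obtained by applying $\chi$ to the eigenvalues.

\section{Dichotomy for cubic graphs}

Our main theorem replaces the degree bound of Theorem~\ref{thm:old} by the best possible one.

\begin{theorem}\label{thm:main}
Let $A$ be a nonnegative symmetric matrix and $D$ a nonnegative diagonal matrix of the same order. Let $A'$ be the principal submatrix of $A$ on $\{i: D_i>0\}$. If $A'$ is block-rank-$1$, then $\EVAL(A,D)$ is in polynomial time. Otherwise $\EVAL_{d,g}(A,D)$ is \#P-hard for all $d\ge3$ and $g\ge3$.
\end{theorem}

For adjacency matrices, the case $d=3$ gives the conjecture of Dyer and Greenhill.

\begin{corollary}
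Suppose that some component of a graph $H$ is not an isolated vertex, a complete graph with all loops, or a complete bipartite graph without loops. Then counting homomorphisms to $H$ is \#P-complete on simple cubic bipartite graphs.
\end{corollary}

Neither nonnegativity nor symmetry can be dropped, even if three is replaced by a larger constant. Part (1) of the next theorem strengthens the negative answer of Xia~\cite{Xia} from complex weights to integer weights. For a matrix that is not symmetric, $Z_A(G)$ is defined by \eqref{eq:Z} on directed graphs $G$.

\begin{theorem}\label{thm:nobound}
For every $\Delta\ge1$ there are
\begin{enumerate}[label=(\arabic*)]
\item a symmetric integer matrix $A$, and
\item a nonnegative integer matrix $A$, which is not symmetric,
\end{enumerate}
for each of which $Z_A(\cdot)$ is \#P-hard in general, but is computable in polynomial time on inputs of maximum degree at most $\Delta$.
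\end{theorem}

States with $D_i=0$ contribute nothing to \eqref{eq:Z}, so from now on $D$ is positive diagonal and $A'=A$. Section~\ref{sec:hard} proves the hardness part of Theorem~\ref{thm:main}. Appendix~\ref{app:easy} recalls the algorithm, Appendix~\ref{app:lemmas} proves two technical lemmas, and Appendix~\ref{app:nobound} proves Theorem~\ref{thm:nobound}.

\section{Hardness proof}\label{sec:hard}

Fix $d,g\ge3$, and suppose that $A$ is not block-rank-$1$. The proof passes through the following objects.

\begin{definition}\label{def:system}
A \emph{splitting system} $(V,e,K,S)$ consists of a Hermitian space $V$ with $\dim V\ge2$, a unit vector $e\in V$, and two signatures:
\begin{enumerate}[label=(\alph*)]
\item a positive definite operator $K$ on $V$ whose largest eigenvalue is $1$ and is simple, with $Ke=e$;
\item a map $S\colon V\to V\otimes V$ whose values are symmetric tensors and which satisfies
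\begin{equation}\label{eq:counit}
(e^*\otimes\id)S=(\id\otimes e^*)S=\id .
\end{equation}
\end{enumerate}
The \emph{Holant problem of the system} is $\Holant(\{e,e^*,K,S,S^*\})$.
\end{definition}

\begin{theorem}\label{thm:system}
The Holant problem of every splitting system is \#P-hard.
\end{theorem}

In Sections~\ref{sec:chains} and~\ref{sec:tosystem} we reduce the Holant problem of some splitting system to $\EVAL_{d,g}(A,D)$. In Sections~\ref{sec:minimal}--\ref{sec:perm} we prove Theorem~\ref{thm:system}.

\subsection{Chain gadgets and the choice of a block}\label{sec:chains}

Bipartite graphs will come with specified sides $U$ and $W$. Let $\cH$ be the class of simple bipartite graphs that have girth at least $g$, maximum degree at most $d$, and no $d$-regular component. For an $I\times J$ matrix $B$ and vectors $x\in\R^I$ and $y\in\R^J$, put
\[
Z_{B,x,y}(G)=\sum_{\xi}\ \prod_{u\in U}x_{\xi(u)}^{\,d-\deg u}\prod_{w\in W}y_{\xi(w)}^{\,d-\deg w}\prod_{(u,w)\in E(G)}B_{\xi(u),\xi(w)},
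\]
where $\xi$ maps $U$ to $I$ and $W$ to $J$. If $G$ is $d$-regular, then $x$ and $y$ play no role, and we write $Z_B(G)$.

\begin{lemma}\label{lem:block}
There are a nonnegative matrix $B$, of rank at least two and with connected support graph, and positive vectors $x,y$, such that computing $Z_{B,x,y}$ on $\cH$ reduces to $\EVAL_{d,g}(A,D)$.
\end{lemma}

\begin{proof}
Let $B_c$ range over the blocks of $D^{1/d}AD^{1/d}$, with row sets $I_c$ and column sets $J_c$. These blocks have the same ranks as those of $A$. A graph $G\in\cG_{d,g}$ is $d$-regular and connected, so $Z_{A,D}(G)=\sum_cZ_{B_c}(G)$. A block $B_c=pq^T$ of rank one contributes $(\sum_ip_i^d)^{|U|}(\sum_jq_j^d)^{|W|}$, which we can subtract. Thus the oracle gives us
\[
Z^+(G)=\sum_{c\in C^+}Z_{B_c}(G)\qquad(G\in\cG_{d,g}),
\]
where $C^+\neq\emptyset$ indexes the blocks of rank at least two.

\emph{Chains.} A $d$-regular bipartite multigraph has no bridge. Otherwise, counting the edges on one side of the bridge in two ways would give two equal numbers that differ by one modulo $d$. Fix a graph in $\cG_{d,g}$ and delete an edge $(u_0,w_0)$, where $u_0\in U$. The resulting graph $\Gamma$ is connected. A \emph{chain of length $t$} from $u\in U$ to $w\in W$ consists of $t$ copies of $\Gamma$ and $t+1$ connecting edges. These join $u$ to $w_0$ in the first copy, $u_0$ in each copy to $w_0$ in the next, and $u_0$ in the last copy to $w$.

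For the block $B_c$, let $(\Gamma_c)_{ji}$ be the sum of the products of edge weights over the assignments of $\Gamma$ with $w_0\mapsto j$ and $u_0\mapsto i$. A chain of length $t$ acts as an edge with matrix $M_c^tB_c$, where $M_c=B_c\Gamma_c$. If $(B_c)_{ij}>0$, then $(\Gamma_c)_{ji}>0$, because we can map one side of $\Gamma$ to $i$ and the other to $j$. Hence $(M_c)_{ii'}>0$ whenever rows $i$ and $i'$ have a common neighbor in the support graph. So $M_c$ is irreducible with positive diagonal. By Theorem~\ref{thm:PF}, if $\lambda_c$ is its largest eigenvalue, then
\begin{equation}\label{eq:limit}
\lambda_c^{-t}M_c^tB_c\longrightarrow x_cy_c^T
\end{equation}
for positive algebraic vectors $x_c$ and $y_c$. Put $\lambda=\max_{c\in C^+}\lambda_c$ and
\[
C=\{c\in C^+:\lambda_c=\lambda\},\qquad Z_c=Z_{B_c,x_c,y_c},\qquad \Phi=\sum_{c\in C}Z_c .
\]

\emph{Computing $\Phi$.} Let $G\in\cH$ be nonempty and \emph{balanced}, meaning that $|U|=|W|$. Add $q=d|U|-|E(G)|$ edges to make it a $d$-regular bipartite multigraph. Every component contains an added edge, because $G$ has no $d$-regular component. If added edges $(u,w)$ and $(u',w')$ lie in different components, replace them by $(u,w')$ and $(u',w)$. This merges the two components, since there are no bridges. We may therefore assume that the multigraph is connected.

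Replace each added edge by a chain of length $t$, and call the result $G_t$. A cycle of $G_t$ lies in $G$, lies in one copy of $\Gamma$, or passes through a whole chain. Hence $G_t\in\cG_{d,g}$ for $t\ge g$. For $t\ge\max(g,m)$, the Jordan forms of the $M_c$ give
\[
Z^+(G_t)=\sum_\nu p_\nu(t)\,\nu^t .
\]
Here $\nu$ ranges over the distinct products of $q$ nonzero eigenvalues of a single $M_c$, and each $p_\nu$ is a polynomial of degree at most $qm$. There are polynomially many unknown coefficients. The values at equally many consecutive integers $t$ determine them through a nonsingular confluent Vandermonde system. Every $\nu\ne\lambda^q$ has $|\nu|<\lambda^q$, and $\lambda^{-qt}Z^+(G_t)\to\Phi(G)$ by \eqref{eq:limit}. So $p_{\lambda^q}$ is the constant $\Phi(G)$, and we have computed it.

\emph{Isolating one block.} Each $Z_c$ is multiplicative over disjoint unions, so we can use the classical argument for the independence of characters. Fix $c_0\in C$. Let $C'$ consist of those $c\in C$ for which some balanced $H_c\in\cH$ has $Z_c(H_c)\ne Z_{c_0}(H_c)$, and fix these graphs. For nonempty balanced $G\in\cH$,
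\begin{align*}
\sum_{C''\subseteq C'}\Phi\Big(G\sqcup\bigsqcup_{c\in C''}H_c\Big)\prod_{c\in C'\setminus C''}\big(-Z_c(H_c)\big)
&=\sum_{b\in C}Z_b(G)\prod_{c\in C'}\big(Z_b(H_c)-Z_c(H_c)\big)\\
&=|C\setminus C'|\,Z_{c_0}(G)\prod_{c\in C'}\big(Z_{c_0}(H_c)-Z_c(H_c)\big).
\end{align*}
The last expression is a fixed nonzero multiple of $Z_{c_0}(G)$. Finally, any $G\in\cH$ can be balanced by adding isolated vertices, each of which multiplies $Z_{c_0}(G)$ by a known positive constant. Take $(B,x,y)=(B_{c_0},x_{c_0},y_{c_0})$.
\end{proof}

\subsection{From a block to a splitting system}\label{sec:tosystem}

\begin{lemma}\label{lem:tosystem}
For $B,x,y$ as in Lemma~\ref{lem:block}, there is a splitting system whose Holant problem reduces to computing $Z_{B,x,y}$ on $\cH$.
\end{lemma}

\begin{proof}
Let $I$ be the row set of $B$, and put
\[
P=\diag(x)^{d-2},\qquad \widetilde K=P^{1/2}B\diag(y)^{d-2}B^TP^{1/2}.
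\]
The matrix $\widetilde K$ is positive semidefinite and has the same rank as $B$. It is also nonnegative and irreducible, with positive diagonal. Let $V\subseteq\C^I$ be its range, so that $\dim V\ge2$, and let $\Pi$ be the orthogonal projection onto $V$. Let $K'$ be the restriction of $\widetilde K$ to $V$. On the standard basis of $\C^I$ define $\widetilde T\varepsilon_i=\alpha_i\,\varepsilon_i\otimes\varepsilon_i$, where $\alpha_i=x_i^{-d/2}$. Let $T=(\Pi\otimes\Pi)\widetilde T|_V$ and $\cF=\{T,T^*,K'\}$.

We first show how to evaluate a network $\Omega$ over $\cF$. A component with only $K'$-nodes is a cycle, and its value is the trace of a power of $K'$. Remove such components. The nodes labeled $T$ or $T^*$ are then the vertices of a cubic multigraph, possibly with loops, with some number $q$ of edges. Each edge passes through some number $s\ge0$ of $K'$-nodes. Let $\Omega_t$ be obtained by inserting $t$ further $K'$-nodes in each edge. Let $G_t$ be the bipartite graph obtained by replacing each edge by a path of length $2(s+t)$, with the vertices of degree three placed in $U$. For $t\ge g$ we have $G_t\in\cH$.

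In $Z_{B,x,y}(G_t)$, such a path contributes the matrix $P^{-1/2}\widetilde K^{s+t}P^{-1/2}$, counting the weights of its inner vertices but not of its ends. Absorb the factors $P^{-1/2}$ into the ends. A vertex of degree three in state $i$ then has weight $x_i^{d-3}x_i^{-3(d-2)/2}=\alpha_i$. Since $\widetilde K^{s+t}=\Pi\widetilde K^{s+t}\Pi$, it follows that $Z_{B,x,y}(G_t)$ is the value of $\Omega_t$. For all $t\ge0$, the value of $\Omega_t$ has the form $\sum_\nu b_\nu\nu^t$, where $\nu$ ranges over the distinct products of $q$ eigenvalues of $K'$. These products are positive and polynomially many. Solving a Vandermonde system gives the $b_\nu$, and hence the value $\sum_\nu b_\nu$ of $\Omega$.

It remains to find a splitting system inside $\langle\cF\rangle$. Let $K$ be $K'$ divided by its largest eigenvalue, and let $e$ be the positive unit Perron vector of $\widetilde K$. Put $M=(e^*\otimes\id)T=(\id\otimes e^*)T$. For $f,f'\in V$ we have
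\[
f'^*Mf=\sum_{i\in I}\alpha_i\,e_i\,\overline{f'_i}\,f_i ,
\]
so $M$ is positive definite on $V$. The projection $ee^*$ onto the top eigenspace of $K$ lies in $\langle\cF\rangle$. Joining the second output of $T$ to its input through $ee^*$ gives the vector $Me$. Applying $ee^*$ to this vector gives a positive multiple of $e$. Hence $e$, $e^*$, $M$ and $S=TM^{-1}$ all lie in $\langle\cF\rangle$, and so does $S^*$. The values of $S$ are symmetric tensors, and \eqref{eq:counit} holds by the definition of $M$. Lemma~\ref{lem:interp} completes the proof.
\end{proof}

\subsection{Minimal systems}\label{sec:minimal}

We turn to Theorem~\ref{thm:system}. Let $(V,e,K,S)$ be a splitting system, and put $\cC=\langle\{e,e^*,K,S,S^*\}\rangle$. Call a subspace $Q\subseteq V$ \emph{available} if it is invariant under $K$ and its orthogonal projection $\Pi_Q$ lies in $\cC$.

Suppose $Q$ is available, $e\in Q$, and $2\le\dim Q<\dim V$. Then
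\[
\big(Q,\ e,\ K|_Q,\ (\Pi_Q\otimes\Pi_Q)S|_Q\big)
\]
is a splitting system. A network over it has the same value as the corresponding network over the original system with $\Pi_Q$ inserted in every wire. So its Holant problem reduces to the original one. By induction on the dimension, we may assume from now on that the system is \emph{minimal}, that is, no such $Q$ exists.

Let $1=\theta_0>\theta_1>\dots>\theta_r>0$ be the distinct eigenvalues of $K$. Write $V_j$ for the eigenspaces and $\Pi_j$ for their projections. Then $r\ge1$ and $V_0=\C e$. By \eqref{eq:counit},
\begin{equation}\label{eq:S}
S=S_0+S_+,\qquad S_0e=e\otimes e,\qquad S_0f=f\otimes e+e\otimes f\quad(f\perp e),
\end{equation}
where the range of $S_+$ lies in $e^\perp\otimes e^\perp$.

A signature $F\colon V^{\otimes a}\to V^{\otimes b}$ has \emph{weight} $\mu$ if $K^{\otimes b}F=\mu FK^{\otimes a}$. Equivalently, $F$ maps the $\kappa$-eigenspace of $K^{\otimes a}$ into the $\mu\kappa$-eigenspace of $K^{\otimes b}$, for every $\kappa$. In particular, the operators on $V$ of weight $1$ are those that commute with $K$. Taking the adjoint inverts the weight. The weight of a gadget is the product of the weights of its nodes, because the factors $K$ and $K^{-1}$ cancel on internal wires.

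Every nonzero signature is uniquely a sum of nonzero parts with distinct weights. We call the part of largest weight its \emph{leading part}. The leading part of a member of $\cC$ is in $\cC$, by Definition~\ref{def:closure}(ii) with $X=K^{\otimes b}$ and $Y=(K^{-1})^{\otimes a}$. We will use three sources of available subspaces.
\begin{enumerate}[label=(A\arabic*)]
\item If $X\in\cC$ commutes with $K$, then its range is available, being the range of $XX^*$.
\item If $Q\ne0$ is available and $j$ is least with $Q\cap V_j\ne0$, then $Q\cap V_j$ is available, being the top eigenspace of $K\Pi_Q$. Also $V_r$ is available, being the top eigenspace of $K^{-1}$.
\item If $F\colon V\to V\otimes V$ lies in $\cC$ and has a single weight, then
\[
\supp F:=\operatorname{span}\{(\id\otimes v^*)Ff:\ v,f\in V\}
\]
is available. Indeed, it is the range of $\tr_2(FF^*)$, which has weight $1$.
\end{enumerate}

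\begin{lemma}\label{lem:subspaces}
The only available subspaces are $0$, $V_0$, $V_r$ and $V$.
\end{lemma}

\begin{proof}
An invariant subspace either contains $e$ or is orthogonal to $e$. An available subspace of the first kind is $V_0$ or $V$, by minimality. Let $j\ge1$ be least such that $V_j$ contains a nonzero available subspace, and let $Q\subseteq V_j$ be any such subspace. By (A2), it suffices to prove that $j=r$ and $Q=V_r$.

Let $F$ be the leading part of $S\Pi_Q$, and let $\mu$ be its weight. The signature $S_0\Pi_Q$ is nonzero and has weight $1$. It cannot be canceled by any part of $S_+\Pi_Q$, since the range of $S_0$ is orthogonal to $e^\perp\otimes e^\perp$. So $\mu\ge1$. The part of $S_+\Pi_Q$ of weight $\mu$ has range in the sum of the spaces $V_a\otimes V_b$ with $a,b\ge1$ and $\theta_a\theta_b=\mu\theta_j$. As $\theta_a,\theta_b<1$, this equation forces $\theta_a,\theta_b>\theta_j$, that is, $a,b<j$.

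If $\mu>1$, then $F$ is that part of $S_+\Pi_Q$. So $\supp F$ is a nonzero available subspace of $V_1\oplus\dots\oplus V_{j-1}$. By (A2), this contradicts the choice of $j$. Hence $\mu=1$, and
\[
Ff\in f\otimes e+e\otimes f+\bigoplus_{1\le a,b<j}V_a\otimes V_b\qquad(f\in Q).
\]
In particular, $(\id\otimes e^*)Ff=f$ and $(\id\otimes f^*)Ff=\|f\|^2e$. Therefore
\[
V_0\oplus Q\ \subseteq\ \supp F\ \subseteq\ V_0\oplus\dots\oplus V_{j-1}\oplus Q .
\]
Minimality gives $\supp F=V$, and so $j=r$ and $Q=V_r$.
\end{proof}

\begin{lemma}\label{lem:L}
The leading part $L$ of $S$ has weight $1$. Its values are symmetric tensors, and it satisfies \eqref{eq:counit}. Moreover $L=S_0+L_+$, where $L_+$ maps each $V_j$ into $\bigoplus_{1\le a,b<j}V_a\otimes V_b$.
\end{lemma}

\begin{proof}
As before, the weight $\mu$ of $L$ is at least $1$. If $\mu>1$, then $L$ is a part of $S_+$. It maps $V_j$ into the sum of the $V_a\otimes V_b$ with $a,b\ge1$ and $\theta_a\theta_b=\mu\theta_j>\theta_r$. Then $\supp L$ is a nonzero available subspace of $V_1\oplus\dots\oplus V_{r-1}$, contrary to Lemma~\ref{lem:subspaces}. So $\mu=1$ and $L=S_0+L_+$, where $L_+$ is the part of $S_+$ of weight $1$. This gives \eqref{eq:counit} and the claim about $L_+$. The values of $L$ are symmetric because $K\otimes K$ commutes with the exchange of the two factors.
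\end{proof}

\subsection{A one-parameter family of edge gadgets}\label{sec:family}

Let $\cM$ be the set of operators $X\in\cC$ on $V$ that commute with $K$ and satisfy $Xe=e$. It is closed under the \emph{parallel composition}
\[
X\star Y=L^*(X\otimes Y)L .
\]
By Lemma~\ref{lem:L}, for $X,Y\in\cM$ and $j\ge1$,
\begin{equation}\label{eq:triangular}
(X\star Y)|_{V_j}=X|_{V_j}+Y|_{V_j}+L_+^*(X\otimes Y)L_+|_{V_j}.
\end{equation}
The last term depends only on the restrictions of $X$ and $Y$ to $V_1,\dots,V_{j-1}$, and it vanishes when $j=1$.

\begin{lemma}\label{lem:family}
There are integers $0=h_0<h_1=1<h_2<\dots<h_r$ such that $\theta_j=\theta_1^{h_j}$. Put $K_z=\sum_jz^{h_j}\Pi_j$ for $z\in\C$, so that $K_0=\Pi_0$ and $K_1=\id$. Then
\[
\cM=\{K_z:z\in\C\}\qquad\text{and}\qquad K_z\star K_w=K_{z+w}.
\]
\end{lemma}

\begin{proof}
If $X\in\cM$ is singular, its range is available, contains $e$, and is not $V$. So its range is $V_0$. Since $X$ preserves each $V_j$, we get $X=\Pi_0$.

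We claim that, for each $z\in\C$, at most one $X\in\cM$ has $z$ as an eigenvalue on $V_1$. For $z=0$ we have just proved this. Suppose $z\ne0$, and let $\Lambda$ be the group generated by $\theta_1,\dots,\theta_r$. Since $\theta_1$ has infinite order and $\C^\times$ is divisible, there is a homomorphism $\chi\colon\Lambda\to\C^\times$ with $\chi(\theta_1)=-z$. Fix one, and note that $\chi(K)\in\cM$. If $X\in\cM$ has the eigenvalue $z$ on $V_1$, then $X\star\chi(K)$ is singular on $V_1$, by \eqref{eq:triangular}. Hence
\[
X\star\chi(K)=\Pi_0 .
\]
By \eqref{eq:triangular}, this equation determines $X|_{V_1},X|_{V_2},\dots,X|_{V_r}$ in turn. This proves the claim.

Suppose some $\theta_j$ is not an integer power of $\theta_1$. Homomorphisms to $\C^\times$ separate the elements of the finitely generated abelian group $\Lambda/\theta_1^{\mathbb Z}$. So some $\chi$ has $\chi(\theta_1)=1$ and $\chi(\theta_j)\ne1$. Then $\chi(K)$ and $\id$ are distinct members of $\cM$ that agree on $V_1$, contrary to the claim. Thus the integers $h_j$ exist.

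For $z\ne0$, the homomorphism $\theta_1^s\mapsto z^s$ shows that $K_z\in\cM$. Also $K_0=ee^*\in\cM$. Since $K_z$ acts on $V_1$ as the scalar $z$, the claim shows that $\cM$ has no other members. Finally, $K_z\star K_w$ lies in $\cM$ and acts on $V_1$ as $z+w$.
\end{proof}

Put $k=h_r\ge1$ and $n=\dim V_r$, and define $R=\tr_2(L\Pi_rL^*)$.

\begin{lemma}\label{lem:trace}
There is a real number $\rho>0$ such that $R=nK_\rho$ and $\tr K_z=(1+z/\rho)^k$ for all $z\in\C$.
\end{lemma}

\begin{proof}
The operator $R$ lies in $\cC$, commutes with $K$, and is positive semidefinite. By \eqref{eq:counit} for $L$, we have $e^*Re=\tr\Pi_r=n$. So $R/n\in\cM$, and $R=nK_\rho$ for some $\rho$. This $\rho$ is an eigenvalue of $R/n$, so $\rho\ge0$. For every $z$,
\[
n\tr K_{z\rho}=\tr(K_zR)=\tr\big(\Pi_rL^*(K_z\otimes\id)L\big)=\tr(\Pi_rK_{z+1})=n(1+z)^k .
\]
The right side is not constant, so $\rho\ne0$. Replacing $z$ by $z/\rho$ finishes the proof.
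\end{proof}

\begin{lemma}\label{lem:onevar}
If $X\in\cC$ commutes with $K$, then there are $\beta,\gamma\in\C$ such that $\tr(K_zX)=(\beta+\gamma z)^k$ for all $z$.
\end{lemma}

\begin{proof}
We have $Xe=ce$ for some scalar $c$. If $c\ne0$, then $X=cK_w$ for some $w$, and $\tr(K_zX)=c(1+wz/\rho)^k$. If $c=0$, then the range of $X$ is available and orthogonal to $e$, so it is $0$ or $V_r$. In that case $\tr(K_zX)=z^k\tr X$.
\end{proof}

\subsection{Reduction from the permanent}\label{sec:perm}

Define trees $L_N\colon V\to V^{\otimes N}$ by $L_1=\id$ and $L_{N+1}=(L_N\otimes\id)L$. For an $N\times N$ matrix $a=(a_{ij})$ over $\C$, build a network $\Omega(a)$ as follows. For each $i\in[N]$ take a copy of the gadget $L_N\Pi_rL_N^*$, which has $N$ inputs and $N$ outputs. For all $i,j\in[N]$, join output $j$ of copy $i$ to input $i$ of copy $j$ through a node labeled $K_{a_{ij}}$. We call this connection the \emph{link} $(i,j)$. Let $\Psi(a)$ be the value of $\Omega(a)$.

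The sum in the next lemma is, up to a constant factor, the $\alpha$-permanent of Vere-Jones~\cite{VJ} with $\alpha=1/\rho$.

\begin{lemma}\label{lem:formula}
For all $N$ and $a$,
\[
\Psi(a)=n^N\Big(\sum_{\sigma}\rho^{\,N-\cyc(\sigma)}\prod_{i=1}^Na_{i\sigma(i)}\Big)^k ,
\]
where $\sigma$ ranges over the permutations of $[N]$.
\end{lemma}

\begin{proof}
Expanding each $K_{a_{ij}}$ as $\sum_la_{ij}^{h_l}\Pi_l$ shows that $\Psi$ is a polynomial in the $a_{ij}$. The tree $L_N$ has weight $1$. So it maps $V_r$ into the sum of the spaces $V_{l_1}\otimes\dots\otimes V_{l_N}$ with $h_{l_1}+\dots+h_{l_N}=k$. Hence $\Psi$ is homogeneous of degree $k$ in each row and in each column of $a$.

A link with $a_{ij}=0$ carries $K_0=ee^*$. By \eqref{eq:counit} for $L$, we may delete this link together with the corresponding leaves of the two trees. A tree with one remaining leaf becomes $\id$, and a tree with two remaining leaves becomes $L$ or $L^*$. If $a$ is the identity matrix, what remains is $N$ loops, each of value $\tr\Pi_r=n$. In particular, $\Psi$ is not the zero polynomial.

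Now fix $(i,j)$, and give arbitrary values in $\C$ to all the other entries of $a$. Removing the node $K_{a_{ij}}$ leaves a gadget with one input and one output. All its nodes lie in $\cC$ and have weight $1$. So its signature $X$ lies in $\cC$ and commutes with $K$, and $\Psi(a)=\tr(K_{a_{ij}}X)$. By Lemma~\ref{lem:onevar}, this is the $k$th power of a polynomial of degree at most one in $a_{ij}$.

Lemma~\ref{lem:power} now shows that $\Psi$ is the $k$th power of a polynomial. That polynomial is homogeneous of degree one in each row and each column, so its monomials correspond to permutations. We may therefore write
\begin{equation}\label{eq:root}
\Psi(a)=n^N\Big(\sum_\sigma c_\sigma\prod_ia_{i\sigma(i)}\Big)^k,\qquad c_{\id}=1 .
\end{equation}

It remains to find the $c_\sigma$. Let $i$ and $i'$ lie in different cycles of $\sigma$. Let $\sigma'$ be obtained from $\sigma$ by exchanging its values at $i$ and $i'$; this merges the two cycles. Let $a$ be the permutation matrix of $\sigma$ with two additional entries, $a_{i\sigma(i')}=z$ and $a_{i'\sigma(i)}=1$. Only $\sigma$ and $\sigma'$ contribute to \eqref{eq:root}, so
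\[
\Psi(a)=n^N(c_\sigma+c_{\sigma'}z)^k .
\]

We can also evaluate $\Omega(a)$ directly, after deleting the links with entry $0$. Each cycle of $\sigma$ that contains neither $i$ nor $i'$ contributes a factor $n$. Follow the cycle of $i$, starting at copy $\sigma(i)$ and ending at copy $i$. We meet one node $L^*$, then one or more nodes $\Pi_r$, and then one node $L$. Together they form $L\Pi_rL^*$, and the link $(i,\sigma(i))$ joins one of its outputs to one of its inputs. Since the values of $L$ are symmetric, the result is the operator $R$, whichever output and input are joined. The cycle of $i'$ gives a second copy of $R$. The two additional links join these copies in a cycle. By Lemma~\ref{lem:trace},
\[
\Psi(a)=n^{\cyc(\sigma)-2}\tr(RK_zR)=n^{\cyc(\sigma)}\tr K_{\rho^2z}=n^{\cyc(\sigma)}(1+\rho z)^k .
\]
Comparing the two expressions at $z=-1/\rho$ gives $c_{\sigma'}=\rho c_\sigma$. Every permutation $\sigma$ is reached from the identity by $N-\cyc(\sigma)$ merges. So $c_\sigma=\rho^{N-\cyc(\sigma)}$.
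\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
We may assume that the system is minimal. Given an $N\times N$ matrix $b$ with entries in $\{0,1\}$, let $\mathbf J$ be the $N\times N$ all-ones matrix, and put
\[
a=\begin{pmatrix}0&b\\ \mathbf J&0\end{pmatrix}.
\]
The network $\Omega(a)$ has $O(N^2)$ nodes, labeled from the fixed finite set $\{L,L^*,\Pi_r,\Pi_0,\id\}\subseteq\cC$. By Lemma~\ref{lem:interp}, we can compute $\Psi(a)$ in polynomial time with an oracle for the Holant problem of the system.

A permutation $\sigma$ of $[2N]$ that contributes to $\Psi(a)$ has the form $\sigma(i)=N+\pi(i)$, $\sigma(N+j)=\tau(j)$, for permutations $\pi$ and $\tau$ of $[N]$. It satisfies $\cyc(\sigma)=\cyc(\tau\pi)$. For fixed $\pi$, the product $\tau\pi$ runs through all permutations of $[N]$. Inserting the elements of $[N]$ into cycles one at a time gives the identity $\sum_\tau\rho^{N-\cyc(\tau)}=\prod_{l=0}^{N-1}(1+l\rho)$. So Lemma~\ref{lem:formula} yields
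\[
\Psi(a)=n^{2N}\Big(\rho^N\prod_{l=0}^{N-1}(1+l\rho)\Big)^k\per(b)^k .
\]
The numbers $n$, $k$ and $\rho>0$ are constants. The factor in front of $\per(b)^k$ is therefore nonzero and computable in polynomial time. We divide by it and take the $k$th root of a nonnegative integer to obtain $\per(b)$. Theorem~\ref{thm:val} completes the proof.
\end{proof}

Lemmas~\ref{lem:block} and~\ref{lem:tosystem}, together with Theorem~\ref{thm:system}, prove the hardness part of Theorem~\ref{thm:main}. The graphs $H_c$, the minimal subspace, and the derivations of the signatures used in $\Omega(a)$ depend only on $A,D,d,g$. They are constants of the reduction, and we make no claim about the cost of finding them from $A$.

\appendix

\section{Tractability part}\label{app:easy}

We recall the known algorithm~\cite{BG,GCD}. Let $A$ be block-rank-$1$, with blocks $p_cq_c^T$ on $I_c\times J_c$. The function $Z_{A,D}$ is multiplicative over components, and an isolated vertex contributes $\tr D$. So let $G$ be connected with at least one edge. If $G$ is bipartite with sides $U$ and $W$, then
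\[
Z_{A,D}(G)=\sum_c\ \prod_{u\in U}\Big(\sum_{i\in I_c}D_i\,p_{c,i}^{\deg u}\Big)\prod_{w\in W}\Big(\sum_{j\in J_c}D_j\,q_{c,j}^{\deg w}\Big).
\]
Since $A$ is symmetric, the sets $I_c$ and $J_c$ are equal or disjoint. If $G$ is not bipartite, only the blocks with $I_c=J_c$ contribute. For these we may take $q_c=p_c$, and each contributes $\prod_{v\in V(G)}\sum_{i\in I_c}D_i\,p_{c,i}^{\deg v}$.

\section{Two technical lemmas}\label{app:lemmas}

The first lemma is the usual spectral interpolation, stated for networks.

\begin{lemma}\label{lem:interp}
If $\cF$ and $\cF'\subseteq\langle\cF\rangle$ are finite, then $\Holant(\cF')\red\Holant(\cF)$.
\end{lemma}

\begin{proof}
The set $\cF'$ is obtained from $\cF\cup\{\id\}$ by a fixed finite number of operations. So it suffices to show that adding one signature to a finite set preserves reducibility. Nodes labeled $\id$ can be suppressed, and a cycle of such nodes contributes $\dim V$. For operation (i), substitute the gadget or factor out the scalar.

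For operation (ii), suppose that the new signature labels $q$ nodes of a network. Replace each of them by the gadget $X^tFY^t$. By multilinearity, the resulting network has value $\sum_\nu b_\nu\nu^t$, where $\nu$ ranges over the distinct products of $q$ elements of $\Sigma$. Here $b_\nu$ is the sum of the values obtained by placing $F_{\mu_1},\dots,F_{\mu_q}$ at the $q$ nodes, over all sequences with $\mu_1\cdots\mu_q=\nu$. There are at most $(q+1)^{|\Sigma|}$ products. They are nonzero, lie in a fixed number field, and have polynomial size. We can therefore find all the $b_\nu$ from a Vandermonde system, using polynomially many values of $t$.

If the new signature is $\sum_\mu\chi(\mu)F_\mu$, the required value is $\sum_\nu\chi(\nu)b_\nu$, and $\chi(\nu)$ is computed from any factorization of $\nu$ over $\Sigma$. If the new signature is $F_{\max\Sigma}$, the required value is $b_\nu$ for $\nu=(\max\Sigma)^q$, because only one sequence has this product.
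\end{proof}

\begin{lemma}\label{lem:power}
Let $\Psi$ be a nonzero polynomial over $\C$ in several variables. Suppose that, whenever all variables but one are given values in $\C$, the result is the $k$th power of a polynomial of degree at most one. Then $\Psi$ is the $k$th power of a polynomial.
\end{lemma}

\begin{proof}
Write $\Psi=c\prod_lp_l^{m_l}$, where the $p_l$ are irreducible and pairwise nonproportional. Fix $l$ and a variable $z$ that occurs in $p_l$. Let $p$ be the product of those irreducible factors in which $z$ occurs. By Gauss's lemma, $p$ is squarefree as a polynomial in $z$ over the field of rational functions in the other variables. So its discriminant with respect to $z$ is a nonzero polynomial. Choose values for the other variables at which this discriminant, the leading coefficient of $p$, and the factors not involving $z$ are all nonzero. Then $\Psi$ becomes a nonzero polynomial in $z$ with a root of multiplicity exactly $m_l$. By hypothesis, $m_l=k$. This holds for every $l$, and $c$ has a $k$th root.
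\end{proof}

\section{No universal bound for signed or directed weights}\label{app:nobound}

We prove Theorem~\ref{thm:nobound} using Prouhet's classical construction of sets with equal power sums. For $\mu\in[2^{\Delta+1}]$, let $\tau(\mu)\in\{0,1\}$ be the parity of the number of ones in the binary expansion of $\mu-1$. Put $p_b(s)=\sum_{\tau(\mu)=b}\mu^s$ for $b\in\{0,1\}$. The polynomial
\[
\sum_\mu(-1)^{\tau(\mu)}z^\mu=z\prod_{i=0}^{\Delta}(1-z^{2^i})
\]
vanishes to order $\Delta+1$ at $z=1$. Hence $p_0(s)=p_1(s)$ for $0\le s\le\Delta$. For large $s$ the largest $\mu$ dominates, so we can fix an even $\ell\ge2$ with $p_0(\ell)\ne p_1(\ell)$.

\begin{proof}[Proof of part (1)]
Let $A_{\mu\nu}=(-1)^{\tau(\mu)\tau(\nu)}\mu\nu$. Then
\[
Z_A(G)=\sum_{\beta\colon V(G)\to\{0,1\}}\ \prod_vp_{\beta(v)}(\deg v)\prod_{(u,v)\in E(G)}(-1)^{\beta(u)\beta(v)} .
\]
If all degrees are at most $\Delta$, the first product does not depend on $\beta$. What remains is the exponential sum of a quadratic form over $\mathbb F_2$, which is computable in polynomial time; see~\cite{GGJT}.

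For hardness, take a path of length two, and join its middle vertex by double edges to $(\ell-2)/2$ new vertices. The middle vertex now has degree $\ell$. Up to a positive constant, this gadget has the matrix with entries $\mu\nu\big(p_0(\ell)+(-1)^{\tau(\mu)+\tau(\nu)}p_1(\ell)\big)$. Two copies in parallel square these entries. The resulting matrix is positive and symmetric and has rank two. Its partition function is \#P-hard by Theorem~\ref{thm:main}, and it reduces to $Z_A$ by substitution.
\end{proof}

\begin{proof}[Proof of part (2)]
Index $A$ by $\{0,1\}\times[2^{\Delta+1}]$. Let $A_{(b,\mu),(b',\mu')}=\mu$ if $b'=b\oplus\tau(\mu)$, and let it be $0$ otherwise. For a vertex $v$ in state $(b,\mu)$, put $\beta^-(v)=b$ and $\beta^+(v)=b\oplus\tau(\mu)$. Then
\[
Z_A(G)=\sum_{\beta^-,\beta^+}\ \prod_vp_{\beta^-(v)\oplus\beta^+(v)}(\operatorname{outdeg}v),
\]
where the sum is over the assignments of bits that satisfy $\beta^+(u)=\beta^-(v)$ for every arc $(u,v)$. If all out-degrees are at most $\Delta$, the summand is constant, and the number of terms is found by computing connected components.

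For hardness, take an undirected graph $G$ and orient it arbitrarily. For each vertex $v$, create a source $s_v$ and $\ell$ sinks, with an arc from $s_v$ to each of them. For each edge $(u,v)$, create a vertex with an arc from $s_u$ and arcs to the $\ell$ sinks of $v$. Put $\beta(v)=\beta^+(s_v)$. The vertex created for $(u,v)$ has weight $p_{\beta(u)\oplus\beta(v)}(\ell)$. Each source and each sink has one unconstrained bit. Summing over that bit gives a known positive factor $p_0(s)+p_1(s)$, where $s$ is the out-degree of the vertex. So the value of $Z_A$ on the new digraph is a known positive multiple of $Z_B(G)$, where
\[
B=\begin{pmatrix}p_0(\ell)&p_1(\ell)\\p_1(\ell)&p_0(\ell)\end{pmatrix}.
\]
This matrix is positive and has rank two, so $Z_B$ is \#P-hard by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
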